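\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\sS}{\mathbf{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\SL}{\widetilde{\mathrm{SL}}_2(\RR)}
\newcommand{\Etwo}{\widetilde{\mathrm{E}}(2)}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\flux}{\operatorname{flux}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\newtheorem{THEOREM}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
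\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Minimal surfaces of prescribed genus in Lie groups]{Minimal surfaces of prescribed genus in unimodular Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53A10; Secondary: 53C42, 53C30}

\begin{abstract}
We prove that $\Nil$, $\Sol$ and $\SL$ contain complete, properly embedded minimal surfaces of every genus with exactly two ends. The same is true for every left-invariant metric on a noncompact, simply connected, unimodular Lie group of dimension three, with the necessary exception of the flat metrics. It follows that every genus occurs in each of the eight Thurston geometries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

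Five of the eight Thurston geometries are known to contain complete, properly embedded minimal surfaces of every genus. This was shown by Lawson \cite{Law} for $\sS^3$, by Hoffman and Meeks \cite{HM} for $\RR^3$, by Rosenberg \cite{Ros} for $\sS^2\times\RR$, and by Morabito \cite{Mor} for $\HH^2\times\RR$. In $\HH^3$, every open orientable surface occurs, by work of Mart\'in and White \cite{MW}.

The other three geometries, $\Nil$, $\Sol$ and $\SL$, are unimodular Lie groups with left-invariant metrics; see \cite{MP} for a survey. They have no reflections in totally geodesic planes, except for two special families in $\Sol$. A good deal is known about their minimal surfaces of genus zero. In $\Nil$, the entire graphs were classified by Fern\'andez and Mira \cite{FM}, and there are rotational \cite{FMP} and non-rotational \cite{DH} embedded annuli. Embedded annuli were found in $\Sol$ by Desmonts \cite{Des}, and in the remaining solvable unimodular group $\Etwo$ by Zang \cite{Zan}. Periodic examples of infinite genus are also known \cite{Car}. To our knowledge, however, it has been an open problem whether any of these spaces contains a complete, properly embedded minimal surface whose genus is finite and positive.

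In this paper we show that each of them contains such surfaces of every genus. The proof applies to all non-flat left-invariant metrics on $\Nil$, $\Sol$, $\Etwo$ and $\SL$. The examples have two ends. This is in sharp contrast with $\RR^3$, where the catenoid is the only connected, properly embedded minimal surface of finite genus with two ends \cite{Col,Sch}.

The main idea comes from the construction of genus-$g$ helicoids by Hoffman, Traizet and White \cite{HTW}. They work with \emph{$Y$-surfaces}: surfaces that are invariant under a half-turn about a geodesic $Y$, and whose handles are all strung along $Y$. Such a handle can move in only one direction. Existence of compact examples then comes from a degree argument, and complete examples come from a limit controlled by the flux of Killing fields.

We use that idea as follows. Each of our groups contains a minimal plane $P$, an axis $Y\subset P$, and a Killing field $\xi$ whose normal component $\varphi$ on $P$ is positive. We push $P$ a little in both directions along $\xi$ and join the two copies by $g+1$ small necks. The necks repel each other, which in $\RR^3$ is fatal. Here they also feel a second force, which points toward larger values of $\varphi$ and which becomes stronger as the necks shrink. On the whole of $P$ this force does not confine them: $\varphi$ is constant along a family of curves in the solvable groups, and it has a saddle in $\SL$. But $\varphi|_Y$ has a strict local maximum, so the necks of a $Y$-surface are trapped. They also remain in a fixed order, so their positions range over a simplex, on which the forces have degree $\pm1$. That fact takes the place of the mod $2$ count by rounded boundary curves in \cite{HTW}.

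Several other ingredients have a history. Balancing small necks by forces is due to Traizet; in particular, necks at critical points of a harmonic function appear in \cite{Tra}, and the equilibrium of repelling points in a well on a line appears in \cite{TW}. Modeling the sheets on a singular solution of the Jacobi equation is the linearized doubling method of Kapouleas \cite{Kap} and Kapouleas--McGrath \cite{KM}. We prove the estimates we need directly. The ends require a separate argument, because we have no perturbation theory for $P$ at infinity. We control them by their flux alone.

The paper is organized as follows. Section~\ref{groups} describes $P$, $Y$ and $\xi$. Section~\ref{main} states the main results, and section~\ref{Ysurf} recalls what we need about $Y$-surfaces. In section~\ref{reduction} we reduce the results to a theorem about compact surfaces. Section~\ref{outer} contains the flux bounds for the ends. In sections~\ref{necks}--\ref{forces} we build the central part of the surface and compute the forces on its necks. In section~\ref{trap} we balance the forces and attach the ends.

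\section{Minimal planes in unimodular Lie groups}\label{groups}

\subsection*{Admissible spaces}
Let $N=\RR^2\times\RR$ have a complete Riemannian metric. We write its points as $(p,z)$, with $p=(p_1,p_2)$. Let $O$ be the origin, and set
\[
P=\{z=0\},\qquad Y=\{p_1=z=0\},\qquad \xi=\partial/\partial z,
\]
\[
\rho_Y(p_1,p_2,z)=(-p_1,p_2,-z).
\]
Let $\nu$ be the unit normal to $P$ for which
\[
\varphi:=\langle\xi,\nu\rangle>0.
\]
Besides its induced metric, $P$ carries the \emph{orbit metric}, in which a vector $v$ has length $|\xi\wedge v|$.

\begin{definition}\label{admissible}
The space $N$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item\label{A1} $\xi$ is a Killing field, $\rho_Y$ is an isometry, and $P$ is minimal.
\item\label{A2} $\varphi|_Y$ has a nondegenerate local maximum at $O$.
\item\label{A3} There is a smooth proper function $b:P\to[0,\infty)$, with $b(O)=0$ and with no other critical point, such that the disks $B_R=\{b\le R\}$ have strictly convex boundary in the orbit metric.
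\end{enumerate}
\end{definition}

\subsection*{Milnor frames}
Let $G$ be a simply connected, unimodular Lie group of dimension three with a left-invariant metric. By \cite[\S4]{Mil}, its Lie algebra has an orthonormal basis with
\[
[E_2,E_3]=c_1E_1,\qquad [E_3,E_1]=c_2E_2,\qquad [E_1,E_2]=c_3E_3.
\]
By changing the basis we may permute the $c_i$ or reverse all their signs. The group is compact when the $c_i$ are all positive or all negative. It is flat when one $c_i$ is zero and the other two are equal. So if $G$ is noncompact and not flat, we can arrange one of the following:
\begin{enumerate}[\upshape(i)]
\item $c_1=0$, $c_3>0$ and $c_2<c_3$. Then $G$ is $\Sol$, $\Nil$ or $\Etwo$ according as $c_2$ is negative, zero or positive.
\item $c_1<0$, $c_2<0$ and $c_3>0$. Then $G=\SL$.
\end{enumerate}

\begin{proposition}\label{groups-admissible}
If $G$ is noncompact and not flat, then it is admissible in the coordinates
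\begin{equation}\label{coords}
(p_1,p_2,z)\mapsto \exp(zE_3)\exp(p_1E_2)\exp(p_2E_1).
\end{equation}
\end{proposition}

\begin{proof}
We identify tangent vectors with elements of the Lie algebra by left translation. The field $\xi$ generates left multiplication by $\exp(zE_3)$. Thus it is a Killing field, and its value at $g$ is $\Ad(g^{-1})E_3$. Let $A_s=\Ad(\exp(-sE_1))$. It preserves the span of $E_2$ and $E_3$, and has determinant $1$ there.

We first check that \eqref{coords} is a diffeomorphism and that condition~\eqref{A3} holds.

In case (i), $E_2$ and $E_3$ span an abelian ideal. Hence $G=\RR^2\rtimes\RR$, and \eqref{coords} is a diffeomorphism. Along $P$, the coordinate fields are $A_{p_2}E_2$, $E_1$ and $\xi=A_{p_2}E_3$, so the orbit metric is
\[
dp_1^2+|A_{p_2}E_3|^2\,dp_2^2.
\]
If $c_2\le0$, the $E_3$-component of $A_sE_3$ is at least $1$. If $c_2>0$, then $A_sE_3$ is periodic in $s$ and nonzero. In both cases the orbit metric is that of the Euclidean plane, and we let $b$ be the squared distance to $O$.

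In case (ii), let $\alpha=\sqrt{-c_1c_3}$ and $\delta=\sqrt{-c_2c_3}$. At points of $P$,
\[
\xi=-\frac{c_1}{\alpha}\sinh(\alpha p_1)E_1+\cosh(\alpha p_1)\Big(\frac{c_2}{\delta}\sinh(\delta p_2)E_2+\cosh(\delta p_2)E_3\Big).
\]
This formula maps $\RR^2$ diffeomorphically onto one sheet of a two-sheeted hyperboloid, which is the adjoint orbit of $E_3$. The stabilizer of $E_3$ is the group $\{\exp(zE_3)\}\cong\RR$. Therefore \eqref{coords} is a diffeomorphism. Along a curve with velocity $v$ we have
\[
\dot\xi=[\xi,v]=\mathsf{C}(\xi\times v),\qquad \mathsf{C}=\operatorname{diag}(c_1,c_2,c_3).
\]
Thus $\mathsf{C}^{-1}\xi$ maps $P$, with its orbit metric, isometrically onto a sheet of a hyperboloid in Euclidean space, and it maps $O$ to the vertex. The height above the vertex is a strictly convex function on that sheet. We let $b$ be this height.

Next we check condition~\eqref{A1}. The map $\rho_Y$ is the automorphism of $G$ that fixes $E_1$ and reverses $E_2$ and $E_3$, so it is an isometry. Conjugating it by left multiplication by $\exp(tE_2)$ gives a half-turn about the curve $P\cap\{p_1=t\}$. That half-turn preserves $P$ and reverses its normal. Hence the mean curvature of $P$ vanishes along each such curve.

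Finally, at the point $\exp(sE_1)$ of $Y$, the plane $P$ is spanned by $E_1$ and $A_sE_2$, and $\xi=A_sE_3$. Therefore
\[
\varphi^{-2}=|A_sE_2|^2=1+c_3(c_3-c_2)s^2+O(s^3).
\]
Since $c_3(c_3-c_2)>0$, condition~\eqref{A2} holds.
\end{proof}

\section{The Main Theorems}\label{main}

\begin{THEOREM}\label{theorem1}
Let $G$ be a noncompact, simply connected, unimodular Lie group of dimension three with a left-invariant metric, and let $g\ge1$. Then $G$ contains a connected, complete, properly embedded minimal surface of genus $g$ with exactly two ends if and only if $G$ is not flat.
\end{THEOREM}

Combined with the results quoted at the start of the introduction, this gives:

\begin{corollary*}
Each of the eight Thurston geometries contains complete, properly embedded minimal surfaces of every genus.
\end{corollary*}

The existence statement does not depend on homogeneity. It is a special case of the following theorem.

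\begin{THEOREM}\label{theorem2}
Let $N$ be an admissible space. For every $g\ge0$, there is a connected, complete, properly embedded minimal surface $M\subset N$ with the following properties:
\begin{enumerate}[\upshape(1)]
\item $M$ has genus $g$ and exactly two ends.
\item $M$ is a $Y$-surface, and $M\cap Y$ consists of $2g+2$ points.
\item One end is the graph $z=u(p)$ of a positive function on a subdomain of $P$. The other end is its image under $\rho_Y$.
\end{enumerate}
\end{THEOREM}

\begin{proof}[Proof of theorem~\ref{theorem1}, assuming theorem~\ref{theorem2}]
If $G$ is not flat, apply proposition~\ref{groups-admissible}. If $G$ is flat, it is isometric to $\RR^3$. There, a properly embedded minimal surface of finite topology with at least two ends has finite total curvature \cite{Col}. A connected, complete, embedded minimal surface of finite total curvature with two ends is a catenoid \cite{Sch}.
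\end{proof}

\begin{remark}
We do not determine the asymptotic shape of the ends. Nor do we know whether the groups in theorem~\ref{theorem1} contain examples of positive genus with only one end.
\end{remark}

From now on, $N$ is a fixed admissible space, and $m=g+1$ is the number of necks.

\section{$Y$-surfaces}\label{Ysurf}

\begin{definition}[\cite{HW,HTW}]
An orientable, $\rho_Y$-invariant surface $S$ is a \emph{$Y$-surface} if $\rho_Y$ preserves its orientation and induces $-1$ on $H_1(S,\ZZ)$.
\end{definition}

We will use the following criterion \cite[Proposition~4.1]{HW}. Suppose that $S$ is connected, open and of finite topology, and that $\rho_Y$ preserves its orientation. Then $S$ is a $Y$-surface if and only if $\rho_Y$ has exactly $2-\chi(S)$ fixed points on $S$.

The basic example is a catenoid whose waist crosses the axis twice. In Euclidean coordinates $(w_1,w_2,t)$, let $r=|w|$, and let $C$ be the catenoid $r=a\cosh(t/a)$. It is a $Y$-surface for the half-turn
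\[
(w_1,w_2,t)\mapsto(-w_1,w_2,-t).
\]
We orient $C$ by the unit normal $(\nu_1,\nu_2,\nu_3)$ that points up on the upper half. The half-turn preserves this normal field. Let $J_0$ be the Jacobi operator of $C$, and let
\[
Z=\nu_2=-aw_2/r^2
\]
be the Jacobi field that comes from translation along the axis of the half-turn. The next lemma is the infinitesimal form of the principle that a handle of a $Y$-surface can move only along $Y$.

\begin{lemma}\label{kernel}
Every bounded solution of $J_0f=0$ that is invariant under the half-turn is a multiple of $Z$.
\end{lemma}

\begin{proof}
The Gauss map identifies $C$ conformally with a twice-punctured sphere, on which the equation becomes $\Delta f+2f=0$. Since $f$ is bounded, the punctures are removable. Thus $f$ is a linear combination of $\nu_1$, $\nu_2$ and $\nu_3$. The half-turn changes the signs of $\nu_1$ and $\nu_3$.
\end{proof}

\section{Complete surfaces as limits of compact surfaces}\label{reduction}

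\subsection*{Minimal graphs}
Because $\xi$ is a Killing field, the metric of $N$ has the form $g_0+|\xi|^2(dz+\beta)^2$, where $g_0$ is a metric and $\beta$ is a $1$-form on $P$. The orbit metric is $|\xi|^2g_0$. Use it to compute gradients, lengths and areas, and to regard $\beta$ as a vector field. Then the graph $z=u(p)$ has area
\[
\int\sqrt{\mu^2+|\nabla u+\beta|^2},\qquad \mu=|\xi|^{-2}.
\]
The graph is minimal if and only if
\begin{equation}\label{mse}
\Div\XX(\nabla u)=0,\qquad\text{where}\quad \XX(q)=\frac{q+\beta}{\sqrt{\mu^2+|q+\beta|^2}}.
\end{equation}
Constants are solutions. For a solution on an annulus, we let
\[
\flux(u)=\oint\XX(\nabla u)\cdot\nn,
\]
where the integral is over any curve going once around the annulus and $\nn$ is its outward normal. Constants have flux $0$.

If $u$ and $u'$ are solutions, then
\begin{equation}\label{difference}
\XX(\nabla u)-\XX(\nabla u')=\mathsf{M}\nabla(u-u'),
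\end{equation}
where $\mathsf{M}$ is an average of the positive definite matrices $D\XX$. So the maximum principle applies to $u-u'$. Multiplying by $\nabla(u-u')$ and integrating also gives the following fact.
\begin{equation}\label{unique}
\parbox{4in}{If two solutions on a compact annulus have the same flux, and their difference is constant on each boundary curve, then their difference is constant.}
\end{equation}

Let $J=\Delta_P+|A|^2+\Ric(\nu,\nu)$ be the Jacobi operator of $P$. Since $J\varphi=0$,
\begin{equation}\label{ground}
J(\varphi u)=\varphi^{-1}\Div_P(\varphi^2\nabla_Pu).
\end{equation}
Thus the second variation of area among graphs is $\int\varphi^2|\nabla_Pu|^2$. The linearization of the flux at $u=0$ is therefore $\oint\varphi^2\,\partial u/\partial\nn$, computed in the induced metric of $P$.

\begin{lemma}\label{graph-limits}
Let $u_i$ be solutions of \eqref{mse} on open sets that exhaust $\Omega\subset P$. After passing to a subsequence, their graphs converge smoothly, with multiplicity one, to a properly embedded and possibly empty minimal surface in $\Omega\times\RR$. Each component of the limit is either a graph or a union of orbits of $\xi$. If the $u_i$ are uniformly bounded, then their derivatives of each order are locally uniformly bounded.
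\end{lemma}

\begin{proof}
The unit normal of a minimal graph, extended by the flow of $\xi$, is a calibration. So the graphs are area-minimizing boundaries, and the convergence follows from the compactness and regularity theorems for such boundaries \cite[\S37]{Sim}. On the limit, the normal component of $\xi$ is a nonnegative Jacobi field. Hence on each component it is either positive or identically zero. A component on which it is positive cannot meet an orbit twice, since nearby graphs would then do the same. If the $u_i$ are uniformly bounded, the limit contains no orbit, and the last assertion follows.
\end{proof}

\subsection*{The compact theorem}
Near $O$, choose isothermal coordinates $(x,y)$ on $P$ in which $\rho_Y$ acts by $(x,y)\mapsto(-x,y)$. Write the induced metric as $\lambda^2(dx^2+dy^2)$, and let $D_s$ be the open coordinate disk of radius $s$ about $O$. We write $\varphi(y)$ for $\varphi(0,y)$. After scaling the coordinates, we may assume that they cover $\overline{D_6}$ and that
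\begin{equation}\label{inward}
y\,\varphi'(y)<0\qquad\text{for }0<|y|\le1.
\end{equation}
We consider only those $R$ for which $\overline{D_6}$ lies in the interior of $B_R$.

\begin{theorem}\label{compact-theorem}
There is a family $\Ss$ of compact, connected, embedded surfaces in $\overline{D_4}\times\RR$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $\Ss$ is compact in the $C^2$ topology.
\item Each $S\in\Ss$ has genus $m-1$ and two boundary curves, and it meets $Y$ in $2m$ points. It is invariant under $\rho_Y$, which preserves its orientation.
\item The part of $S$ over $\overline{D_4}\setminus D_2$ consists of the graph of a positive function $u_S$ and the image of that graph under $\rho_Y$.
\item\label{extends} For every $R$, there is a minimal $S\in\Ss$ such that $u_S$ extends to a positive solution of \eqref{mse} on $B_R\setminus D_2$.
\end{enumerate}
\end{theorem}

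The point is that $\Ss$ does not depend on $R$, so no handle is lost as $R\to\infty$.

\begin{proposition}
Theorem~\ref{compact-theorem} implies theorem~\ref{theorem2}.
\end{proposition}

\begin{proof}
Let $R_i\to\infty$, and let $S_i$ and $u_i$ be the surfaces and the extended functions given by assertion~\eqref{extends}. Pass to a subsequence so that the $S_i$ converge to a minimal surface $S\in\Ss$, and so that the graphs of the $u_i$ converge over $P\setminus\overline{D_2}$ as in lemma~\ref{graph-limits}.

Let $E$ be the component of the limit that contains the graph of $u_S$ over $D_4\setminus\overline{D_2}$. It is the graph of a function $u$ on a connected open set $\Omega$, and $u_i\to u$ locally uniformly on $\Omega$. By the strong maximum principle, $u>0$. Therefore
\[
M=S\cup E\cup\rho_YE
\]
is a properly embedded, and hence complete, minimal surface.

We claim that $\Omega\cup D_4$ is simply connected. Let $\Gamma$ be a Jordan curve in that set, and let $K$ be the open disk it bounds. The $u_i$ are positive, and they are uniformly bounded on $(\Gamma\setminus D_3)\cup\partial D_3$. By the maximum principle, they are uniformly bounded on $K\setminus\overline{D_3}$. By lemma~\ref{graph-limits}, the limit is a smooth graph over that set. Each component of $K\setminus\overline{D_3}$ meets $\Omega$, because its boundary lies in $\Omega$. So each component is contained in $\Omega$, and the claim follows.

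Thus $M$ is obtained from $S$ by attaching an annulus to each boundary curve. It has genus $m-1$ and two ends. Since $\rho_Y$ has $2m=2-\chi(M)$ fixed points on $M$, it is a $Y$-surface.
\end{proof}

The rest of the paper is the proof of theorem~\ref{compact-theorem}.

\section{Flux bounds for graphs over annuli}\label{outer}

Here we show that a graph with small flux is almost constant near its inner boundary, however large the outer boundary may be. Let $\Omega_R=B_R\setminus D_2$.

\begin{proposition}\label{outer-proposition}
There are constants $\delta>0$ and $C_0$, independent of $R$, with the following property. Suppose that $\theta\in C^{2,1/2}(\partial D_2)$ differs from a constant by at most $\delta$ in norm, and that $0\le F\le\delta$. Then \eqref{mse} has a unique solution $u\in C^{2,1/2}(\Omega_R)$ such that
\[
u=\theta\text{ on }\partial D_2,\qquad u\text{ is constant on }\partial B_R,\qquad \flux(u)=F.
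\]
It depends continuously on $(\theta,F)$, and
\begin{align}
&u\ge\min\theta\quad\text{on }\Omega_R,\label{lower}\\
&u\le\max\theta+C_0F\quad\text{on }\overline{D_5}\setminus D_2,\label{upper}\\
&\|u-\min\theta\|_{C^{4,1/2}(\partial D_4)}\le C_0(\osc\theta+F).\label{smooth}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $\|\theta\|_{C^{2,1/2}}\le\delta$. Uniqueness follows from \eqref{unique}. We first prove a priori estimates, so let $u$ be a solution, and let $h$ be its value on $\partial B_R$. If $\zeta$ is a Lipschitz function that vanishes on $\partial D_2$ and equals a constant $k$ on $\partial B_R$, then
\begin{equation}\label{test}
\int_{\Omega_R}\XX(\nabla u)\cdot\nabla\zeta=\int_{\Omega_R}\big(\XX(\nabla u)-\XX(0)\big)\cdot\nabla\zeta=kF.
\end{equation}
Over any compact subset of $P$, there are positive constants with
\begin{equation}\label{coercive}
\big(\XX(q)-\XX(0)\big)\cdot q\ge c\min(|q|^2,|q|),\qquad \XX(q)\cdot q\ge|q|-C.
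\end{equation}

{\bf Step 1}: \emph{The lower bound.} Take $\zeta=\min(u-\min\theta,0)$ in \eqref{test}. Then $kF\le0$, so $\zeta\equiv0$ by \eqref{coercive}. This proves \eqref{lower}.

{\bf Step 2}: \emph{The local upper bound.} Let $k=\max_{\partial D_5}u-\max\theta$. By the maximum principle, it suffices to prove that $k\le C_0F$, and we may assume that $k>0$. Let
\[
\zeta=\min\big((u-\max\theta)_+,\,k\big).
\]
By the maximum principle again, $\zeta=k$ on $\partial B_R$, and $\zeta=k$ somewhere on each circle $\partial D_s$ with $5\le s\le6$. The mean of $\zeta$ on $\partial D_s$ is at most $C\int_{D_6\setminus D_2}|\nabla\zeta|$, and its oscillation there is at most $\int_{\partial D_s}|\nabla\zeta|$. Integrating in $s$ gives
\[
k\le C\int_{D_6\setminus D_2}|\nabla\zeta|.
\]
The middle integrand in \eqref{test} is nonnegative everywhere. So by \eqref{coercive},
\[
\int_{D_6\setminus D_2}\min(|\nabla\zeta|^2,|\nabla\zeta|)\le CkF.
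\]
Hence $k\le C(kF)^{1/2}+CkF$, with $C$ independent of $R$. For small $\delta$, this proves \eqref{upper}.

By lemma~\ref{graph-limits}, the derivatives of $u$ are now bounded near $\partial D_4$, independently of $R$. Apply the Schauder estimates to the linear equation for $u-\min\theta$ given by \eqref{difference}. After enlarging $C_0$, we get \eqref{smooth}.

{\bf Step 3}: \emph{A global bound.} The constants $C_R$ in this step and the next may depend on $R$. Let $\TT=\nabla b/|\nabla b|$. Since the level curves of $b$ are convex, $\Div\TT\ge0$. Comparing $\partial D_2$ with a small level curve of $b$, we see that
\[
c_*:=\oint_{\partial D_2}\TT\cdot\nn>0.
\]
Suppose that $k=h-\max\theta>0$, and let $\zeta=(u-\max\theta)_+$, so that $0\le\zeta\le k$. Then
\[
\int|\nabla\zeta|\ge\int\TT\cdot\nabla(\zeta-k)=c_*k+\int(k-\zeta)\Div\TT\ge c_*k.
\]
By \eqref{test} and \eqref{coercive}, $kF\ge c_*k-C_R$. Choosing $\delta\le c_*/2$, we conclude that $|u|\le C_R$.

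{\bf Step 4}: \emph{Gradient bounds.} Near $\partial D_2$ we use the smallness of $u$. Let $\zeta$ be the solution on $\overline{D_3}\setminus D_2$ of
\[
\Div(D\XX(0)\nabla\zeta)=-1,\qquad \zeta|_{\partial D_2}=0,\qquad \zeta|_{\partial D_3}=1.
\]
Let $\tilde\theta$ be an extension of $\theta$ with $C^2$ norm at most $C\delta$. By steps 1 and 2, $|u|\le C\delta$ on $\partial D_3$. So for a large fixed $K$ and small $\delta$, the functions $\tilde\theta\pm K\delta\zeta$ are upper and lower barriers. This choice of $\delta$ does not depend on $R$.

Near $\partial B_R$ we use convexity. Let $s$ be the distance to $\partial B_R$, so that $\Delta s<0$ for small $s$. Let $\zeta=K^{-1}\log(1+K's)$, and let $W^2=\mu^2+|\nabla\zeta+\beta|^2$. Where $\zeta'\ge1$, we have
\[
W\Div\XX(\nabla\zeta)\le\frac{\mu^2}{W^2}\zeta''+\zeta'\Delta s+C_R\le-\frac{K}{C_R}+C_R.
\]
The same computation applies with $\beta$ replaced by $-\beta$. Thus, for large $K$ and then large $K'$, the functions $h\pm\zeta$ are barriers on a thin collar, as in \cite[Chapter~14]{GT}. Hence $|\nabla u|\le C_R$ on $\partial\Omega_R$.

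On the graph of $u$, the normal component $\Theta>0$ of $\xi$ is a Jacobi field, so $\Delta\Theta\le C_R\Theta$. Also $|\Delta z|\le C_R$, and the tangential gradient of $z$ is bounded away from zero wherever $|\nabla u|$ is large. At an interior maximum of $Kz-\log\Theta$, we get
\[
0\ge K^2|\nabla z|^2-C_RK-C_R.
\]
For large $K$, this bounds $|\nabla u|$ at that point. Since $z$ is bounded, it follows that $|\nabla u|\le C_R$ on all of $\Omega_R$.

{\bf Step 5}: \emph{Existence.} By \cite[Chapters~13 and~6]{GT}, the $C^1$ bound gives a bound in $C^{2,1/2}(\Omega_R)$. Consider the problems with data $(s\theta,sF)$, for $0\le s\le1$. The set of $s$ for which there is a solution contains $0$, and it is closed by the estimates. The linearized problem has index zero, and it has no kernel by the argument for \eqref{unique}. So the set is also open, and the solution depends continuously on the data.
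\end{proof}

\section{Placing necks along $Y$}\label{necks}

\subsection*{Parameters}
Fix $\gamma>0$ so small that
\begin{equation}\label{gamma}
\gamma^{-1}\min\varphi^2>1+m\max|\varphi\varphi'|,
\end{equation}
where the extrema are taken over $|y|\le1/2$. Let $\Lambda$ and $\Lambda'$ be constants, to be chosen in section~\ref{trap}. For small $\eps>0$, set $L=\log(1/\eps)$ and
\begin{align*}
\Yy&=\{y\in\RR^m:\ y_1\ge-\tfrac12,\ \ y_{j+1}-y_j\ge\gamma/L,\ \ y_m\le\tfrac12\},\\
\Kk&=\{\psi\in C^{4,1/2}(\partial D_4):\ \textstyle\oint\psi=0,\ \ \osc\psi\le\Lambda\eps,\ \ \|\psi\|_{C^{4,1/2}}\le\Lambda'\eps\}.
\end{align*}
We give $\Kk$ the $C^4$ topology. Then $\Yy\times\Kk$ is compact and convex. The necks will be centered at the points $q_j=(0,y_j)$ of $Y$, and $\psi$ will describe the boundary.

In sections~\ref{necks}--\ref{forces}, constants may depend on $N$, $m$, $\gamma$, $\Lambda$ and $\Lambda'$, but not on $\eps$ or on $(y,\psi)\in\Yy\times\Kk$. We always take $\eps$ sufficiently small.

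\subsection*{Coordinates near $P$}
Use a $\rho_Y$-invariant cutoff to interpolate between the gradient of the signed distance to $P$, near $\overline{D_1}$, and the field $\xi/\varphi(p)$, outside $D_{3/2}$. Flowing from $P$ for time $t$ gives coordinates $(x,y,t)$ near $\overline{D_5}$ with these properties:
\begin{enumerate}[\upshape(i)]
\item $\rho_Y(x,y,t)=(-x,y,-t)$;
\item over $D_1$, the metric is $\lambda^2(dx^2+dy^2)+dt^2+O(t)$;
\item outside $D_{3/2}$, we have $t=\varphi z$, and the curves $t\mapsto(x,y,t)$ are orbits of $\xi$.
\end{enumerate}
Along $P$, the normal component of $\partial/\partial t$ is $1$. So the mean curvature of a graph $t=U(p)$ is
\[
JU+Q(U),
\]
where $Q$ is quasilinear and vanishes to second order at $U=0$. Our sign convention is that the linearized mean curvature is the Jacobi operator.

\subsection*{The linear model}
By \eqref{ground}, the Dirichlet problem for $J$ on $D_4$ is uniquely solvable and obeys the maximum principle. Let $v_\psi$ be the solution of $Jv_\psi=0$ with boundary values $\varphi\psi$. Let $G_j$ be the solution of $JG_j=2\pi\delta_{q_j}$ with boundary values $0$, and write
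\[
G_j(p)=\log|p-q_j|+R_j(p).
\]
The Laplacian of $R_j$ has only a logarithmic singularity, so $R_j$ is bounded in $C^{1,1/2}$. Rescaled interior estimates then give $|\nabla^iR_j|\le C|p-q_j|^{3/2-i}$ for $2\le i\le4$.

Let $\lambda_j=\lambda(q_j)$. Near $q_j$ we use the coordinates $w=\lambda_j(p-q_j)$, and we write $r_j=|w|$. Given neck sizes $a_j>0$, set
\[
v=\eps L\varphi+v_\psi+\sum_ja_jG_j,\qquad e_j=v-a_j\log(2r_j/a_j).
\]
The function $a_j\log(2r_j/a_j)$ describes the end of a catenoid of waist radius $a_j$. The error $e_j$ is $C^1$ near $q_j$.

\begin{lemma}\label{sizes}
There are sizes $a_j=\eps(\varphi(y_j)+o(1))$, depending continuously on $(y,\psi)$, such that $e_j(q_j)=0$ for every $j$.
\end{lemma}

\begin{proof}
In terms of $\alpha_j=a_j/\eps$, the equations are
\[
\alpha_j=\varphi(y_j)+\frac1L\Big(\frac{v_\psi(q_j)}\eps+\sum_{l\ne j}\alpha_lG_l(q_j)+\alpha_jR_j(q_j)-\alpha_j\log\frac{2\lambda_j}{\alpha_j}\Big).
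\]
On the box $\frac12\min\varphi\le\alpha_j\le2\max\varphi$, the expression in parentheses and its derivatives in $\alpha$ are $O(\log L)$. Apply the contraction mapping theorem.
\end{proof}

We use these sizes from now on. Let $\ell_j(w)$ be the linear part of $e_j$ at $q_j$. Differentiating the formula for $v$ gives
\begin{equation}\label{slope}
\lambda_j\frac{\partial\ell_j}{\partial w_2}=\eps L\varphi'(y_j)+\sum_{l\ne j}\frac{a_l}{y_j-y_l}+O(\eps).
\end{equation}
Let $d=\gamma\min_{\overline{D_1}}\lambda/(12L)$, and let $r=\min_jr_j$. The disks $\{r_j\le3d\}$ are disjoint, and $r=r_j$ on the $j$th one. On that disk, for $0\le i\le4$,
\begin{equation}\label{e-bounds}
|\nabla^ie_j|\le C\eps L\,r^{1-i},\qquad |\nabla^i(e_j-\ell_j)|\le C\eps L^2\,r^{3/2-i}.
\end{equation}

\subsection*{The approximate solution}
Fix a smooth function $\eta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Set
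\[
\eta_j=\eta(r_j/d),\qquad \chi_j=1-\eta(r_j/a_j),
\]
\[
U_j=a_j\arccosh(r_j/a_j),\qquad \kappa_j=U_j-a_j\log(2r_j/a_j).
\]
For $r_j\ge2a_j$ we have $|\nabla^i\kappa_j|\le C\eps^3r_j^{-2-i}$. Define
\[
U=\begin{cases}a_j\log(2r_j/a_j)+\eta_j\kappa_j+\chi_je_j&\text{where }a_j\le r_j\le3d,\\ v&\text{on the rest of }\overline{D_4}\cap\{r\ge3d\}.\end{cases}
\]
Let $\Sigma$ be the union of the graph $t=U$ and its image under $\rho_Y$. Where $r_j\le2a_j$, it coincides with the catenoid $C_j=\{r_j=a_j\cosh(t/a_j)\}$. Thus $\Sigma$ consists of two sheets joined by $m$ necks, and each neck crosses $Y$ twice. We use the normal that points up on the upper sheet. Then invariant normal fields correspond to $\rho_Y$-invariant functions.

Away from the regions $\{r_j<2a_j\}$, the estimates above give
\begin{equation}\label{U-bounds}
c\eps\le U\le C\eps L,\qquad |\nabla^iU|\le C(\eps r^{-i}+\eps L)\quad(1\le i\le4).
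\end{equation}
For the lower bound, note that $|U-U_j|\le C\eps Lr$ where $r_j\le3d$. This is $o(\eps)$ for $r\le L^{-2}$, and it is $O(\eps)$ for $L^{-2}\le r\le3d$, where $U_j\ge c\eps L$. Where $r\ge3d$, we have $v\ge\eps L\varphi-C\eps\log L$.

It follows that $\Sigma$ is embedded and has an embedded tubular neighborhood of radius $c\eps$. After dilation by $1/r$ about any of its points, $\Sigma$ has uniformly bounded geometry.

We identify $\Sigma\cap\{r_j\le3d\}$ with part of $C_j$ by moving points in the $t$ direction. By \eqref{e-bounds}:
\begin{equation}\label{close}
\parbox{4in}{After dilation by $1/r$, the surface $\Sigma$ is within $C\eps L$ of $C_j$ in $C^4$, and the ambient metric is within $Cr$ of the Euclidean metric $|dw|^2+dt^2$ in $C^4$.}
\end{equation}

Let $\tau_j$ be the $\rho_Y$-invariant function on $C_j$ that equals $\nu_3\chi_j\ell_j$ on the upper half. In the next proposition, each $O(\cdot)$ bound also holds for $r$ times the gradient.

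\begin{proposition}\label{error}
The mean curvature $H_\Sigma$ of $\Sigma$ is $O(\eps^2L^2r^{-2})$ everywhere. Where $r_j\le3d$,
\begin{equation}\label{H-expansion}
H_\Sigma=J_0\tau_j+O\big(\eps^2r^{-2}\log(2r/a_j)\big),\qquad J_0\tau_j=O(\eps^3Lr^{-3}).
\end{equation}
\end{proposition}

\begin{proof}
Where $r\ge3d$, we have $H_\Sigma=Q(v)$, and the first assertion follows from \eqref{U-bounds}. Elsewhere it follows from \eqref{H-expansion}.

Where $r_j\le2a_j$, we have $\Sigma=C_j$ and $\tau_j=0$. There $H_\Sigma=O(1)$, by the statement about the metric in \eqref{close}. So it remains to treat the upper sheet over $2a_j\le r_j\le3d$. In that region $Lr\le C$, and hence
\[
|U|\le C\eps\log(2r/a_j),\qquad |\nabla^iU|\le C\eps r^{-i}\quad(1\le i\le4).
\]

Write the Euclidean mean curvature of a graph as $\Delta_0U+Q_0(U)$, where $\Delta_0$ is the Laplacian in $w$. The operator $Q_0$ is linear in $\nabla^2U$, with coefficients that depend only on $\nabla U$ and vanish to second order. Since the metric is Euclidean at $q_j$,
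\begin{equation}\label{H1}
\begin{aligned}
Q(U)-Q_0(U)&=O\big((|U|+r|\nabla U|)|\nabla^2U|+|U|^2+|\nabla U|^2\big)\\
&=O\big(\eps^2r^{-2}\log(2r/a_j)\big).
\end{aligned}
\end{equation}

Next, $Jv=0$ and $U-v=\eta_j\kappa_j-(1-\chi_j)e_j$. Also, $J$ differs from $\Delta_0$ by a bounded potential and by $O(r)\Delta_0$. Use \eqref{e-bounds}, the bounds on $\kappa_j$, and the identities $\Delta_0\kappa_j=\Delta_0U_j$ and $\Delta_0\ell_j=0$. This gives
\begin{equation}\label{H2}
JU=J(U-v)=\Delta_0U_j+\Delta_0(\chi_j\ell_j)+O(\eps^2r^{-2}).
\end{equation}

Finally,
\[
U-U_j=\chi_j\ell_j+\chi_j(e_j-\ell_j)-(1-\eta_j)\kappa_j.
\]
Expand $Q_0$ about $U_j$. The last two terms above contribute $O(\eps^3L^2r^{-5/2})$ to the linear part of the expansion, and the quadratic remainder is $O(\eps^3L^2r^{-2})$. Hence
\begin{equation}\label{H3}
Q_0(U)=Q_0(U_j)+DQ_0(U_j)(\chi_j\ell_j)+O(\eps^2r^{-2}).
\end{equation}

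Now add \eqref{H1}, \eqref{H2} and \eqref{H3}. The terms $\Delta_0U_j+Q_0(U_j)$ cancel, since $C_j$ is minimal. The terms
\[
\Delta_0(\chi_j\ell_j)+DQ_0(U_j)(\chi_j\ell_j)
\]
are the first variation of the mean curvature of $C_j$ under the vertical displacement $\chi_j\ell_j$. So their sum is $J_0\tau_j$. It is $O(L)$ for $r\le3a_j$. For $r\ge3a_j$, it equals $DQ_0(U_j)\ell_j=O(\eps^3Lr^{-3})$.
\end{proof}

\section{Solving the equation up to forces along $Y$}\label{solve}

All functions on $\Sigma$ in this section are $\rho_Y$-invariant. Let $J_\Sigma=\Delta_\Sigma+|A_\Sigma|^2+\Ric(\nu,\nu)$, and define the weight
\[
\omega=(\eps/r)^{1/4}r^{-2}.
\]
For each point of $\Sigma$, dilate by $1/r$ about that point and consider a ball of small fixed radius. Let $\|f\|$ be the supremum of the $C^{2,1/2}$ norms of $f$ on these balls. Let $\|E\|_*$ be the supremum of the $C^{0,1/2}$ norms of $E$ on these balls, each divided by the value of $\omega$ at the center. By proposition~\ref{error},
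\begin{equation}\label{H-norm}
\|H_\Sigma\|_*\le C\eps^{7/4}L^2.
\end{equation}
Near the $j$th neck, let
\[
Z_j=-a_jw_2/r_j^2,\qquad W_j=a_j^{-2}\eta(r_j/a_j)Z_j.
\]

\begin{proposition}\label{linear}
For each $E$, there are unique $f$ and $k\in\RR^m$ such that
\[
J_\Sigma f=E+\sum_jk_jW_j,\qquad f|_{\partial\Sigma}=0,\qquad \int_\Sigma fW_j=0\quad(1\le j\le m).
\]
They satisfy $\|f\|+|k|\le C\|E\|_*$.
\end{proposition}

\begin{proof}
The problem has Fredholm index zero, so it suffices to prove the estimate. By the Schauder estimates, it is enough to bound $\sup|f|+|k|$.

We first construct a barrier on the sheets. Let $\Phi_0$ be the solution of $J\Phi_0=-1$ on $D_4$ with boundary values $0$, and set
\[
\Phi=K\varphi+K\eps^{1/4}\Phi_0-\sum_j\big(\eps/|p-q_j|\big)^{1/4}.
\]
Since $J(|p-q_j|^{-1/4})\ge c|p-q_j|^{-9/4}-C$, we can fix $K$ so that
\[
J\Phi\le-c\,\omega\quad\text{and}\quad1\le\Phi\le C\qquad\text{where }r\ge\eps.
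\]
Regard $\Phi$ as a function on the upper sheet, and let $s=\eps/r+\eps L$. By \eqref{U-bounds}, the second-order coefficients of $J_\Sigma$ and $J$ differ by $O(s)$. The first-order coefficients differ by $O(s/r)$, and the potentials differ by $O(s/r+s^2/r^2)$. So, for any large number $T$,
\[
|J_\Sigma\Phi-J\Phi|\le C(s\omega+s/r+s^2/r^2)\le C(T^{-1}+\eps^{1/2})\,\omega\qquad\text{where }r\ge T\eps.
\]
Fix $T$ so large that $J_\Sigma\Phi\le-\frac c2\omega$ and $W_j=0$ in that region. The maximum principle then gives
\begin{equation}\label{to-necks}
\sup_\Sigma|f|\le C\Big(\|E\|_*+\sup_{r\le T\eps}|f|\Big).
\end{equation}

Suppose the estimate fails. Then there is a sequence with $\eps\to0$, $\sup|f|+|k|=1$ and $\|E\|_*\to0$. By \eqref{to-necks}, after passing to a subsequence there is a $j$ for which $|k_j|+\sup_{r_j\le T\eps}|f|$ stays away from zero. Dilate by $1/a_j$ about $q_j$. In the limit, we get a bounded invariant function $f$ on the catenoid of waist radius $1$ and a number $k_j$, not both zero, such that
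\[
J_0f=k_j\eta(r)Z,\qquad \int\eta(r)Zf=0.
\]
Multiply the first equation by $Z$ and integrate by parts. The boundary terms tend to zero, because $|Z|+r|\nabla Z|\le C/r$ and $|f|+r|\nabla f|\le C$. Hence $k_j=0$. By lemma~\ref{kernel}, $f$ is a multiple of $Z$, and the second equation then forces $f=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{nonlinear}
For each $(y,\psi)\in\Yy\times\Kk$, there is a unique $f$ with
\[
\|f\|\le\eps^{5/3},\qquad f|_{\partial\Sigma}=0,\qquad \int_\Sigma fW_j=0\quad(1\le j\le m),
\]
whose normal graph $S=S(y,\psi)$ has mean curvature of the form $\sum_jk_jW_j$. The surface $S$ is embedded. Both $S$ and $k$ depend continuously on $(y,\psi)$.
\end{proposition}

\begin{proof}
The mean curvature of the normal graph is $H_\Sigma+J_\Sigma f+\mathcal{N}(f)$. Since $\Sigma$ has bounded geometry at scale $r$,
\begin{equation}\label{quadratic}
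|\mathcal{N}(f)-\mathcal{N}(f')|\le Cr^{-3}(\|f\|+\|f'\|)\,\|f-f'\|
\end{equation}
whenever $\|f\|,\|f'\|\le\eps^{5/3}$. The same bound holds for the scaled H\"older norms. Note that $r^{-3}\le C\omega/\eps$.

Consider the map that sends $f$ to the solution given by proposition~\ref{linear} with $E=-H_\Sigma-\mathcal{N}(f)$. On the ball $\|f\|\le\eps^{5/3}$, it has Lipschitz constant $O(\eps^{2/3})$. By \eqref{H-norm}, it sends that ball into the ball of half the radius. So it has a unique fixed point, at which the linearized problem is invertible.

The surface $\Sigma$ varies continuously in $C^{3,1/2}$ with $(y,\psi)$. Continuity of $S$ and $k$ therefore follows from the implicit function theorem. The surface $S$ is embedded because $\|f\|=o(\eps)$.
\end{proof}

The surface $S$ is minimal if and only if $k=0$, and in any case it is minimal away from the necks. By property (iii) of the coordinates, its upper sheet over $\overline{D_4}\setminus D_2$ is the graph $z=u_S(p)$ of a solution of \eqref{mse}, where
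\begin{equation}\label{uS}
u_S=\eps L+\frac{v_\psi}{\varphi}+\sum_j\frac{a_jG_j}{\varphi}+O(\eps^{5/3})\quad\text{in }C^{2,1/2},
\end{equation}
and $u_S=\eps L+\psi$ on $\partial D_4$. In particular, $u_S>0$ and $\nabla u_S=O(\eps)$. By the linearized flux formula of section~\ref{reduction} and Green's identity,
\begin{equation}\label{flux-S}
\flux(u_S)=\oint\Big(\varphi\frac{\partial v}{\partial\nn}-v\frac{\partial\varphi}{\partial\nn}\Big)+o(\eps)=2\pi\sum_ja_j\varphi(y_j)+o(\eps).
\end{equation}

\section{Computing the forces}\label{forces}

We define the \emph{force} on the $j$th neck to be
\[
\Ff_j=-\frac{\lambda_jk_j}{4\pi\eps^2L}\int_\Sigma W_jZ_j.
\]
The integral is positive. Thus $S(y,\psi)$ is minimal if and only if $\Ff=(\Ff_1,\dots,\Ff_m)$ vanishes.

\begin{proposition}\label{force-proposition}
As $\eps\to0$, uniformly on $\Yy\times\Kk$,
\[
\Ff_j=\varphi(y_j)\varphi'(y_j)+\frac1L\sum_{l\ne j}\frac{\varphi(y_j)\varphi(y_l)}{y_j-y_l}+o(1).
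\]
\end{proposition}

\begin{proof}
Multiply the equation
\[
\sum_lk_lW_l=H_\Sigma+J_\Sigma f+\mathcal{N}(f)
\]
by $\tilde Z=\eta_jZ_j$ and integrate over $\Sigma$. The left side gives $k_j\int W_jZ_j$. We estimate the three terms on the right, using $|\tilde Z|\le C\eps/r$.

By \eqref{quadratic},
\[
\Big|\int\mathcal{N}(f)\tilde Z\Big|\le C\eps^{10/3}\int\eps r^{-4}\le C\eps^{7/3}.
\]

By \eqref{close}, $|(J_\Sigma-J_0)\tilde Z|\le C(r+\eps L)\eps r^{-3}$. The function $J_0\tilde Z$ is supported where $r\ge2d$, and it is $O(\eps r^{-3})$ there. Hence $|J_\Sigma\tilde Z|\le C\eps Lr^{-2}$, and
\[
\Big|\int\tilde Z\,J_\Sigma f\Big|=\Big|\int f\,J_\Sigma\tilde Z\Big|\le C\eps^{8/3}L^2.
\]

The error term in \eqref{H-expansion} contributes at most
\[
C\int\eps^3r^{-3}\log(2r/a_j)\le C\eps^2.
\]
In the remaining term $\int\tilde ZJ_0\tau_j$, we may use the Euclidean area element of $C_j$, remove the cutoff, and integrate over all of $C_j$. By \eqref{close} and \eqref{H-expansion}, this changes the integral by $O(\eps^3L^2)$. Now $J_0Z_j=0$, and $\tau_j$ vanishes near the waist. So Green's identity on the two halves of $C_j$ gives
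\[
\int_{C_j}Z_jJ_0\tau_j=2\lim_{s\to\infty}\oint_{r=s}\Big(Z_j\frac{\partial\ell_j}{\partial r}-\ell_j\frac{\partial Z_j}{\partial r}\Big)=-4\pi a_j\frac{\partial\ell_j}{\partial w_2}.
\]

Altogether,
\[
k_j\int W_jZ_j=-4\pi a_j\frac{\partial\ell_j}{\partial w_2}+O(\eps^2).
\]
The proposition now follows from \eqref{slope} and lemma~\ref{sizes}, since $L|y_j-y_l|\ge\gamma$.
\end{proof}

\section{Trapping the necks: the proof of theorem~\ref{compact-theorem}}\label{trap}

Let $\Pi:\RR^m\to\Yy$ be the nearest point projection. The following lemma says that the forces can neither push a neck out of the interval $[-\frac12,\frac12]$ nor push two necks together.

\begin{lemma}\label{trap-lemma}
If $\eps$ is small and $\Pi(y+\Ff(y,\psi))=y$, then $y$ is in the interior of $\Yy$ and $\Ff(y,\psi)=0$.
\end{lemma}

\begin{proof}
The hypothesis says that $\Ff$ lies in the outward normal cone of $\Yy$ at $y$. Thus
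\[
\Ff_j=s_j-s_{j-1}
\]
for some numbers $s_0,\dots,s_m\ge0$. Here $s_0=0$ unless $y_1=-\frac12$, and $s_m=0$ unless $y_m=\frac12$. For $0<i<m$, we have $s_i=0$ unless $y_{i+1}-y_i=\gamma/L$.

Sum the formula of proposition~\ref{force-proposition} over $j\le i$. The interactions among the first $i$ necks cancel, leaving
\begin{equation}\label{partial}
s_i-s_0=\sum_{j\le i}\varphi(y_j)\varphi'(y_j)-\frac1L\sum_{j\le i<l}\frac{\varphi(y_j)\varphi(y_l)}{y_l-y_j}+o(1).
\end{equation}

Suppose that $y_1=-\frac12$. Let $i$ be the first index for which $i=m$ or $y_{i+1}-y_i>1/(4m)$. Then $s_i=0$, so the left side of \eqref{partial} is at most $0$. But $y_1,\dots,y_i$ lie in $[-\frac12,-\frac14]$, so by \eqref{inward} the first sum on the right is bounded below by a positive constant. The second term is $O(1/L)$. This is a contradiction. Hence $y_1>-\frac12$ and $s_0=0$. The same argument, starting from the other end, shows that $y_m<\frac12$ and $s_m=0$.

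Now suppose that $y_{i+1}-y_i=\gamma/L$ for some $i$. The left side of \eqref{partial} is $s_i\ge0$. By \eqref{gamma}, the right side is at most $-1+o(1)$. This is again a contradiction. So $y$ is an interior point, and all the $s_i$ vanish.
\end{proof}

\begin{remark}
For fixed $\psi$, a continuous self-map of the convex set $\Yy$ has fixed point index $1$. So the lemma shows that the zeros of $\Ff(\cdot,\psi)$ have total degree $\pm1$. When they are nondegenerate, their number is odd. The proof below does not need nondegeneracy.
\end{remark}

\begin{proof}[Proof of theorem~\ref{compact-theorem}]
For $(y,\psi)\in\Yy\times\Kk$, let
\[
S=S(y,\psi),\qquad \theta=u_S|_{\partial D_2},\qquad F=\flux(u_S).
\]
These depend continuously on $(y,\psi)$.

The function $v_\psi/\varphi$ has boundary values $\psi$, and by \eqref{ground} it solves an elliptic equation with no zeroth-order term. By Harnack's inequality, its oscillation on $\overline{D_2}$ is at most $\vartheta\osc\psi$, for a constant $\vartheta<1$. So by \eqref{uS}, \eqref{flux-S} and lemma~\ref{sizes},
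\begin{equation}\label{theta-bound}
\osc\theta\le\vartheta\Lambda\eps+C_1\eps,\qquad 0<F\le C_1\eps.
\end{equation}
The constant $C_1$ depends only on $N$ and $m$, although how small $\eps$ must be depends also on $\Lambda$ and $\Lambda'$.

With $C_0$ as in proposition~\ref{outer-proposition}, we now choose
\[
\Lambda=\frac{C_1(1+C_0)}{1-\vartheta},\qquad \Lambda'=2C_0\big(\vartheta\Lambda+2C_1\big).
\]
Then we fix $\eps$ so small that all the preceding results hold, and so that $(\theta,F)$ always satisfies the hypotheses of proposition~\ref{outer-proposition}. None of these choices involves $R$. Let
\[
\Ss=\{S(y,\psi):(y,\psi)\in\Yy\times\Kk\}.
\]
This family has the first three properties in the theorem.

To prove the fourth, fix $R$. Let $u$ be the solution on $\Omega_R$ with data $(\theta,F)$ given by proposition~\ref{outer-proposition}. Let $\psi'$ be $u|_{\partial D_4}$ minus its mean value. By \eqref{lower}, \eqref{upper} and \eqref{theta-bound},
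\[
\osc\psi'\le\osc\theta+C_0F\le\Lambda\eps.
\]
By \eqref{smooth} and \eqref{theta-bound}, $\|\psi'\|_{C^{4,1/2}}\le\Lambda'\eps$. Thus
\[
(y,\psi)\mapsto\big(\Pi(y+\Ff(y,\psi)),\,\psi'\big)
\]
is a continuous map from the compact convex set $\Yy\times\Kk$ to itself. By Schauder's theorem, it has a fixed point.

At the fixed point, $\Ff=0$ by lemma~\ref{trap-lemma}, so $S$ is minimal. The solutions $u$ and $u_S$ agree on $\partial D_2$ and have the same flux. They differ by a constant on $\partial D_4$, because $\psi'=\psi$. By \eqref{unique}, they coincide on $\overline{D_4}\setminus D_2$. Hence $u$ extends $u_S$ to $\Omega_R$. By \eqref{lower}, $u\ge\min\theta>0$.

This proves theorem~\ref{compact-theorem}, and with it theorems~\ref{theorem2} and~\ref{theorem1}.
\end{proof}

\begin{thebibliography}{HTW}

\bibitem[Car]{Car} S.~Cartier, \emph{Saddle towers in Heisenberg space}, preprint, 2014.

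\bibitem[Col]{Col} P.~Collin, \emph{Topologie et courbure des surfaces minimales proprement plong\'ees de $\RR^3$}, Ann. of Math. \textbf{145} (1997), 1--31.

\bibitem[DH]{DH} B.~Daniel and L.~Hauswirth, \emph{Half-space theorem, embedded minimal annuli and minimal graphs in the Heisenberg group}, Proc. Lond. Math. Soc. \textbf{98} (2009), 445--470.

\bibitem[Des]{Des} C.~Desmonts, \emph{Constructions of periodic minimal surfaces and minimal annuli in $\Sol$}, Pacific J. Math. \textbf{276} (2015), 143--166.

\bibitem[FM]{FM} I.~Fern\'andez and P.~Mira, \emph{Holomorphic quadratic differentials and the Bernstein problem in Heisenberg space}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5737--5752.

\bibitem[FMP]{FMP} C.~Figueroa, F.~Mercuri, and R.~Pedrosa, \emph{Invariant surfaces of the Heisenberg groups}, Ann. Mat. Pura Appl. \textbf{177} (1999), 173--194.

\bibitem[GT]{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

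\bibitem[HM]{HM} D.~Hoffman and W.~H. Meeks III, \emph{Embedded minimal surfaces of finite topology}, Ann. of Math. \textbf{131} (1990), 1--34.

\bibitem[HTW]{HTW} D.~Hoffman, M.~Traizet, and B.~White, \emph{Helicoidal minimal surfaces of prescribed genus}, Acta Math. \textbf{216} (2016), 217--323. Part~I appeared as arXiv:1304.5861.

\bibitem[HW]{HW} D.~Hoffman and B.~White, \emph{On the number of minimal surfaces with a given boundary}, Ast\'erisque \textbf{322} (2008), 207--224; arXiv:0807.0933.

\bibitem[Kap]{Kap} N.~Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem[KM]{KM} N.~Kapouleas and P.~McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. \textbf{11} (2023), 299--439.

\bibitem[Law]{Law} H.~B. Lawson, Jr., \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

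\bibitem[MW]{MW} F.~Mart\'in and B.~White, \emph{Properly embedded, area-minimizing surfaces in hyperbolic $3$-space}, J. Differential Geom. \textbf{97} (2014), 515--544.

\bibitem[MP]{MP} W.~H. Meeks III and J.~P\'erez, \emph{Constant mean curvature surfaces in metric Lie groups}, Contemp. Math. \textbf{570} (2012), 25--110.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. \textbf{21} (1976), 293--329.

\bibitem[Mor]{Mor} F.~Morabito, \emph{A Costa--Hoffman--Meeks type surface in $\HH^2\times\RR$}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1--36.

\bibitem[Ros]{Ros} H.~Rosenberg, \emph{Minimal surfaces in $M^2\times\RR$}, Illinois J. Math. \textbf{46} (2002), 1177--1195.

\bibitem[Sch]{Sch} R.~Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem[Sim]{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol.~3, 1983.

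\bibitem[Tra]{Tra} M.~Traizet, \emph{On minimal surfaces bounded by two convex curves in parallel planes}, Comment. Math. Helv. \textbf{85} (2010), 39--71.

\bibitem[TW]{TW} M.~Traizet and M.~Weber, \emph{Hermite polynomials and helicoidal minimal surfaces}, Invent. Math. \textbf{161} (2005), 113--149.

\bibitem[Zan]{Zan} Y.~Zang, \emph{Constructions of helicoidal minimal surfaces and minimal annuli in $\widetilde{E(2)}$}, Ann. Global Anal. Geom. \textbf{62} (2022).

\end{thebibliography}

\end{document}
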